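\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Liouville theorems up to the critical exponent for fully nonlinear singular operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\section{Introduction}

Up to the Sobolev exponent, the positive solutions of $\Delta u+u^q=0$ in $\R^N$, $N\ge3$, are completely described by the radial ones:
\begin{itemize}
\item For $1<q<\frac{N+2}{N-2}$ there is no positive solution (Gidas and Spruck \cite{GS}). As a consequence, the Dirichlet problem for $\Delta u+\lambda u+u^q=0$ in a bounded smooth domain has a positive solution whenever $\lambda$ is below the first eigenvalue.
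\item For $q=\frac{N+2}{N-2}$ there is exactly one, up to translation and scaling (Caffarelli, Gidas and Spruck \cite{CGS}).
\end{itemize}
For the $p$-Laplacian the first statement is due to Serrin and Zou \cite{SZ}. The second was proved for solutions of finite energy in \cite{Sc,V}, and under other restrictions in \cite{CMR,Ou}. All these proofs use integration by parts or the Kelvin transform.

\bigskip
Birindelli and Demengel \cite{BD} showed that the first eigenvalue does not need a variational structure. For singular or degenerate elliptic operators $F(\nabla u,D^2u)$, homogeneous of degree $1+\alpha$ with $\alpha>-1$, they proved that
$$\bar\lambda=\sup\{\lambda:\ F(\nabla\varphi,D^2\varphi)+\lambda\varphi^{1+\alpha}\le0\ \mbox{ for some }\varphi>0\mbox{ in }\Omega\}$$
is the threshold for the maximum principle, and that it has a positive eigenfunction. In this paper we show that the two statements above do not need a variational structure either. We study
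\begin{equation}\label{E}
F(\nabla u,D^2u)+u^q=0,\qquad q>1+\alpha,
\end{equation}
in dimension $N\ge2$, for the two model families in their class:
\begin{itemize}
\item[(P)] $F(\xi,X)=|\xi|^\alpha\M^\pm_{a,A}(X)$, where $\M^\pm_{a,A}$ are the Pucci operators;
\item[(Q)] $F(\xi,X)=|\xi|^\alpha\big(\tr X+(p-2)|\xi|^{-2}X\xi\cdot\xi\big)$, where $1<p<\infty$.
\end{itemize}
In both families $\alpha>-1$ is arbitrary. Family (Q) contains $|\nabla u|^\alpha\Delta u$, the normalized $p$-Laplacian ($\alpha=0$) and the $p$-Laplacian ($\alpha=p-2$).

Two exponents will be used throughout:
$$\beta=\frac{2+\alpha}{q-1-\alpha},\qquad
\tau=\begin{cases}(N-1)a/A-1&\mbox{for }\M^+_{a,A},\\ (N-1)A/a-1&\mbox{for }\M^-_{a,A},\\ (N-p)/(p-1)&\mbox{for (Q)}.\end{cases}$$
If $u$ solves (\ref{E}), so does $s^{-\beta}u(x/s)$ for every $s>0$. When $\tau>0$, $F$ annihilates $|x|^{-\tau}$.

Let $U(r)$ be the decreasing radial solution of (\ref{E}) with $U(0)=1$. We call $q$ {\em subcritical} if $U$ vanishes at a finite radius. We call it {\em critical} if $U$ stays positive, $\tau>\beta$, and $r^\tau U(r)$ is bounded.

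For the Pucci operators with $\alpha=0$, $N\ge3$ and $\tau>0$, Felmer and Quaas \cite{FQ} found a number $q^*>1+2/\tau$ such that $q^*$ is critical and $q$ is subcritical exactly when $q<q^*$. For $a<A$ no formula for $q^*$ is known. In case (Q) the radial equation is, up to a constant factor, that of the $(2+\alpha)$-Laplacian in the real dimension $1+(1+\alpha)\frac{N-1}{p-1}$. By the classical radial theory (see \cite{CFM}) the same description holds for $p<N$, with
$$q^*=1+\alpha+\frac{(2+\alpha)^2(p-1)}{(1+\alpha)(N-p)},$$
and every $q$ is subcritical for $p\ge N$.

Much less was known without radial symmetry. Cutr\`\i\ and Leoni \cite{CL} excluded positive supersolutions for the Pucci operators when $\tau\le\beta$; see \cite{BD0} for singular operators and \cite{AS} for general uniformly elliptic ones. For supersolutions that range is optimal. Whether the Liouville theorem for {\em solutions} holds for all $q<q^*$ has been an open question since \cite{FQ}. It is what restricts the existence theorem of Quaas and Sirakov \cite{QS} to $q\le1+2/\tau$. We refer to \cite{BEQ,BGLP,D} for related work on superlinear problems. Our first result answers the question.

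\begin{theo}\label{liou}
Let $F$ be of type (P) or (Q). Equation (\ref{E}) has a positive viscosity solution in $\R^N$ if and only if $q$ is not subcritical.
\end{theo}
At the critical exponent we obtain the full classification.
\begin{theo}\label{class}
If $q$ is critical, every positive viscosity solution of (\ref{E}) in $\R^N$ has the form
$$u(x)=s^{-\beta}\,U\big(|x-\bar x|/s\big),\qquad s>0,\ \bar x\in\R^N.$$
\end{theo}
Neither theorem assumes any bound, decay or integrability. Both rest on local estimates.
\begin{theo}\label{est}
Let $u$ be a positive viscosity solution of (\ref{E}) in a domain $\Omega\ne\R^N$, and let $d(x)={\rm dist}(x,\partial\Omega)$. There is a constant $C$, depending only on $F$, $N$ and $q$, such that:
\begin{itemize}
\item[(i)] if $q$ is subcritical, $u(x)\le Cd(x)^{-\beta}$ and $|\nabla u(x)|\le Cd(x)^{-\beta-1}$;
\item[(ii)] if $q$ is critical, $u(x)^{\tau/\beta-1}\,\inf_\Omega u\le Cd(x)^{-\tau}$.
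\end{itemize}
\end{theo}
For the Laplacian, (ii) is Schoen's Harnack inequality (see \cite{LZ}). The link with the first eigenvalue is the following.

\begin{cor}\label{dir}
Let $\M=\M^\pm_{a,A}$, let $\Omega\subset\R^N$, $N\ge3$, be a bounded smooth domain, and let $q>1$ be subcritical for $\M$. The problem
$$\M(D^2u)+\lambda u+u^q=0\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }\partial\Omega$$
has a positive solution if and only if $\lambda<\bar\lambda$.
\end{cor}

To our knowledge these results are new for the Pucci operators, already when $\alpha=0$, and for the normalized $p$-Laplacian. The divergence case $\alpha=p-2$ is included, but we make no claim of priority for it.

\bigskip
The proofs use no integral identity. To each point $x$ we attach the unique rescaling of $U$ whose value and slope, at some radius, equal $u(x)$ and $|\nabla u(x)|$. The inverse $P(x)$ of its scale turns out to satisfy a maximum principle.

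The idea of comparing $|\nabla u|$ with the slope of a model solution at the same height is not ours. It appears in Modica's inequality \cite{Mo}, in the eigenvalue estimates of Kr\"oger \cite{K} and Bakry and Qian \cite{BQ}, and more recently in \cite{EM}. For the critical equation in divergence form, $P$ is a power of the explicit $P$-function of \cite{CMR,CFP,Ou}. Pointwise gradient estimates for the subcritical Laplace equation are developed in \cite{Lu}. We also use the point selection argument of \cite{PQS}. What we add is that the comparison holds for the nonsmooth operators (P), with a model that is not explicit, and that it can replace the Pohozaev identity in the blow-up analysis at the critical exponent.

\bigskip
Some questions remain open:
\begin{itemize}
\item {\bf Other operators.} Do the theorems hold for every rotation invariant operator in the class of \cite{BD}? Our proof uses that the normal and tangential eigenvalues of the Hessian enter $F$ additively.
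\item {\bf The Dirichlet problem for $\alpha\neq0$.} To extend Corollary \ref{dir} one needs a Liouville theorem in a half space.
\end{itemize}

Section 2 fixes the notation and defines $P$. Section 3 contains the maximum principle for $P$ and a rigidity result. Theorem \ref{est} is proved in Section 4, and the other results in Section 5. The properties of $U$ that we use are proved in the appendix.

\section{Preliminaries}

We treat both families at once by writing $F(\xi,X)=|\xi|^\alpha\cF(\xi/|\xi|,X)$, with
$$\cF(e,X)=\M(X)+b\,Xe\cdot e,\qquad \M(X)=\tr\phi(X),\qquad\phi(t)=a_+t^+-a_-t^-.$$
Here $t^\pm=\max(\pm t,0)$. In case (P), $b=0$, and $(a_+,a_-)$ is $(A,a)$ for $\M^+_{a,A}$ and $(a,A)$ for $\M^-_{a,A}$. In case (Q), $a_\pm=1$ and $b=p-2$. We set
$$c_\pm=a_\pm+b,\qquad\phi_*(t)=c_+t^+-c_-t^-,\qquad\sigma=(N-1)a_-,$$
so that $\tau=\sigma/c_+-1$. From now on $\M^-$ is the minimal Pucci operator with the ellipticity constants of $\cF$.

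Solutions are understood as in \cite{BD}.
\begin{defi}\label{def}
Let $u$ and $h$ be continuous. Then $u$ is a solution of $F(\nabla u,D^2u)=h$ if $h=0$ on every ball where $u$ is constant, and if $F(\nabla\varphi,D^2\varphi)\le h$ (resp. $\ge h$) at every point where a $C^2$ function $\varphi$ with nonzero gradient touches $u$ from below (resp. above).
\end{defi}
We use the following known facts.
\begin{itemize}
\item[(R1)] Solutions are locally $C^{1,\theta}$ for some $\theta>0$, with interior estimates in terms of $\sup|u|$ and $\sup|h|$. See \cite{IS,BDL} for (P) and \cite{AR} for (Q).
\item[(R2)] Solutions are stable under locally uniform convergence of $u$ and $h$ (see \cite{BD}). By (R1), such convergence of $u$ takes place in $C^1_{\rm loc}$.
\item[(R3)] If $h$ is H\"older continuous, $u$ is $C^2$ near each point where $\nabla u\ne0$. Indeed, by (R1) it solves there a convex or concave uniformly elliptic equation with H\"older data, and \cite[Chapter 8]{CC} applies.
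\item[(R4)] If $w\ge0$ satisfies $\M^-(D^2w)\le C(|\nabla w|+w)$ in a ball in the viscosity sense, and vanishes at one point, then $w\equiv0$ (see \cite{BDa}).
\end{itemize}

For decreasing radial functions, (\ref{E}) reads
\begin{equation}\label{ode}
|U'|^\alpha\Big(\phi_*(U'')+\sigma\frac{U'}r\Big)+U^q=0.
\end{equation}
Let $[0,R_0)$, $R_0\le\infty$, be the interval on which $U$ is positive. The construction of $U$ and the proof of the next proposition are postponed to the appendix.

\begin{prop}\label{rad}
Let $q$ be subcritical or critical. Then $U'(0)=0$, $U'<0$ on $(0,R_0)$, and the following hold.
\begin{itemize}
\item[(i)] $W=|U'|\,U^{-1-1/\beta}$ increases strictly from $0$ to $\infty$ on $[0,R_0)$.
\item[(ii)] There is $r_*\in(0,R_0)$ such that $U''<0$ on $(0,r_*)$ and $U''>0$ on $(r_*,R_0)$.
\item[(iii)] If $q$ is subcritical, $U'(R_0)<0$. If $q$ is critical, there is $L>0$ such that $r^\tau U\to L$ and $r^{\tau+1}|U'|\to\tau L$ as $r\to\infty$.
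\end{itemize}
\end{prop}

In Sections 3 and 4, $q$ is subcritical or critical. Define $g$ on $[0,1]$ by
$$g(U(r))=|U'(r)|$$
and by continuity at $0$. Then $gg'=U''$, and $g$ is $C^1$ on $(0,1)$ and smooth away from $z_*=U(r_*)$. We have $g'>0$ on $(0,z_*)$ and $g'<0$ on $(z_*,1)$. The function associated in the same way with $U_s(r)=s^{-\beta}U(r/s)$ is $g_s(z)=s^{-\beta-1}g(s^\beta z)$.

Let $z>0$ and $t\ge0$. By Proposition \ref{rad}(i) there is a unique $s>0$ such that $t=g_s(z)$, namely
$$s^\beta=z^{-1}\,U\big(W^{-1}(tz^{-1-1/\beta})\big).$$
It is continuous in $(z,t)$ and decreasing in $t$. For a positive solution $u$ we set
$$P(x)=1/s,\qquad\mbox{where }\ |\nabla u(x)|=g_s(u(x)).$$
Thus $P$ is continuous, it scales like the inverse of a length, and
\begin{equation}\label{Pchar}
P\le1/s\iff u\le s^{-\beta}\ \mbox{ and }\ |\nabla u|\le g_s(u).
\end{equation}
When $P\le1$ we write $\rho=U^{-1}(u)$. By (\ref{Pchar}), $|\nabla\rho|\le1$ on $\{\rho>0\}$, so $\rho$ is $1$-Lipschitz on convex sets.

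\section{Maximum principle and rigidity results}

In this section $f(z)$ is either $z^q$ or $0$. For a positive function $\gamma(z)$ and $c>0$, let
$$\cE_c[\gamma]=c\gamma^2\gamma''-(1+\alpha)f\gamma^{-\alpha}\gamma'+f'\gamma^{1-\alpha}-\frac{(S^+)^2}{\sigma\gamma},\qquad S=f\gamma^{-\alpha}+c\gamma\gamma'.$$
Take $f=z^q$ and $z\neq z_*$, and let $c=c_\pm$ according to the sign of $g'(z)$. Equation (\ref{ode}) says that $S=\sigma g/r$ for $\gamma=g$, where $z=U(r)$. Differentiating this identity in $z$, with $dr/dz=-1/g$, we find
\begin{equation}\label{Eg}
\cE_c[g]=0.
\end{equation}
The same holds for each $g_s$. It also holds for $f=0$ and the function $g$ associated with $r^{-\tau}$, when $\tau>0$.

The key step is the following inequality of Bochner type. It does not require third derivatives of $u$.

\begin{lemme}\label{boch}
Let $u$ be a positive solution of $F(\nabla u,D^2u)+f(u)=0$ near $x_0$, with $\nabla u(x_0)\neq0$ and $z=u(x_0)$. Let $\gamma$ and $\psi$ be $C^2$ functions with $\gamma'(z)\ne0$ and $\psi(x_0)=0$, such that
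$$|\nabla u|\le\gamma(u)+\psi\ \mbox{ near }x_0,\ \mbox{ with equality at }x_0.$$
Let $c=c_\pm$ according to the sign of $\gamma'(z)$. Then
\begin{equation}\label{B}
\cE_c[\gamma](z)+C|\nabla\psi(x_0)|\ge\M^-\big(-D^2\psi(x_0)\big),
\end{equation}
where $C$ depends only on $F$, $N$ and bounds for $|D^2u(x_0)|$, $f$, $\gamma^{\pm1}$, $|\gamma'|^{\pm1}$ and $|\gamma''|$ at $z$.

If moreover $\psi\equiv0$, $\cE_c[\gamma](z)=0$ and $S(z)>0$, then, with $e=\nabla u(x_0)/|\nabla u(x_0)|$,
\begin{equation}\label{umb}
D^2u(x_0)=\gamma\gamma'\,e\otimes e-\frac S\sigma\,(I-e\otimes e).
\end{equation}
\end{lemme}

\noindent{\it Proof.} By (R3), $u$ is $C^2$ near $x_0$. It solves $\cF(n,D^2u)=h$, where $n=\nabla u/|\nabla u|$ and $h=-f(u)|\nabla u|^{-\alpha}$ are $C^1$. Put
$$X=D^2u(x_0),\quad\Pi=I-e\otimes e,\quad\mu=\gamma\gamma',\quad\eps=|\nabla\psi(x_0)|,$$
with $\gamma$ and its derivatives evaluated at $z$. The first order condition at $x_0$ is
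\begin{equation}\label{first}
Xe=\mu e+\nabla\psi(x_0).
\end{equation}

We begin by differentiating the equation in the direction $e$. Since
$$|\nabla u|-u_e=\frac{|\Pi\nabla u|^2}{|\nabla u|+u_e}=\frac{|\Pi X(x-x_0)|^2}{2\gamma}+o(|x-x_0|^2),$$
the function $u_e$ has at $x_0$ a superjet with Hessian
$$Y=\gamma'X+\gamma^2\gamma''\,e\otimes e+D^2\psi(x_0)-\gamma^{-1}X\Pi X.$$
For $\delta>0$, therefore, $u_e$ minus a quadratic polynomial with Hessian $Y_\delta=Y+\delta I$ has a strict local maximum at $x_0$. The quotients $(u(\cdot+te)-u)/t$ converge uniformly to $u_e$ as $t\downarrow0$. Hence there are points $x_t\to x_0$ such that
$$D^2u(x_t+te)\le X_t+tY_\delta,\qquad X_t=D^2u(x_t).$$

Now $\M(X)$ is the maximum or the minimum of $\tr(BX)$ over the symmetric matrices $B$ with eigenvalues between $a_-$ and $a_+$. Call $B$ optimal for $X$ if it attains this value. Then
$$\M(X_t+tY_\delta)-\M(X_t)\le t\tr(B_tY_\delta),$$
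where $B_t$ is optimal for $X_t+tY_\delta$ in the case of a maximum, and for $X_t$ in the case of a minimum. Subtract the equations at $x_t+te$ and $x_t$, use ellipticity and divide by $t$. Let $t\to0$ and then $\delta\to0$ along subsequences. Since $n_e(x_0)=\Pi Xe/\gamma$, we obtain a matrix $B$, optimal for $X$, such that
\begin{equation}\label{diff}
h_e(x_0)\le\tr(\cA Y)+2b\gamma^{-1}|\Pi Xe|^2,\qquad\cA=B+b\,e\otimes e.
\end{equation}

Next we evaluate the terms of (\ref{diff}). An optimal $B$ acts as $a_+$ on the positive eigenspaces of $X$ and as $a_-$ on the negative ones, so $BX=\phi(X)$. By the spectral theorem and (\ref{first}),
$$|\phi(X)e-\phi(\mu)e|\le C|Xe-\mu e|=C\eps.$$
Hence $\mu Be=\phi(\mu)e+O(\eps)$, and $\cA e\cdot e=c+O(\eps)$.

Let $\lambda_1,\dots,\lambda_{N-1}$ be the eigenvalues of $\Pi X\Pi$ on $e^\perp$. By (\ref{first}), $\Pi Xe=O(\eps)$, and $X$ differs by $O(\eps)$ from $\mu\,e\otimes e+\Pi X\Pi$. Therefore
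\begin{align*}
\tr(\cA X\Pi X)&=\tr(\phi(X)X)-\phi(X)e\cdot Xe+b|\Pi Xe|^2=\sum_i\phi(\lambda_i)\lambda_i+O(\eps),\\
\sum_i\phi(\lambda_i)&=h(x_0)-c\mu+O(\eps)=-S+O(\eps).
\end{align*}
Also $\tr(\cA X)=h(x_0)=-f\gamma^{-\alpha}$ and $h_e(x_0)=-f'\gamma^{1-\alpha}+\alpha f\gamma^{-\alpha}\gamma'+O(\eps)$. Inserting these in (\ref{diff}) gives
$$\cE_c[\gamma]+\tr(\cA D^2\psi)+C\eps\ge\frac1\gamma\Big(\sum_i\phi(\lambda_i)\lambda_i-\frac1\sigma\Big[\Big(\sum_i\phi(\lambda_i)\Big)^-\Big]^2\Big).$$
The right hand side is nonnegative, because
$$\sum_i\phi(\lambda_i)\lambda_i\ge a_-\sum_i(\lambda_i^-)^2\ge\frac1\sigma\Big(a_-\sum_i\lambda_i^-\Big)^2\ge\frac1\sigma\Big[\Big(\sum_i\phi(\lambda_i)\Big)^-\Big]^2.$$
This proves (\ref{B}). Under the additional assumptions, $\eps=0$ and these inequalities are equalities. Then all the $\lambda_i$ equal $-S/\sigma$, which is (\ref{umb}). \hfill$\Box$

\bigskip
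The next result says that a contact between $|\nabla u|$ and $g(u)$ propagates to all lower heights.

\begin{prop}\label{mp}
{\rm(i)} Let $u$ solve (\ref{E}) in $\R^N$, with $0\le u\le1$ and $|\nabla u|\le g(u)$. Let $\Sigma$ be the closure of $\{(u(x),|\nabla u(x)|):x\in\R^N\}$, and call $z$ a {\em contact level} if $(z,g(z))\in\Sigma$. If $z_0$ is a contact level, so is every $z\in[0,z_0]$.

{\rm(ii)} If $u$ is a positive solution of (\ref{E}) in a neighborhood of a closed ball $\bar B$, then $\max_{\bar B}P=\max_{\partial B}P$.
\end{prop}

\noindent{\it Proof.} (i) By (R1) and (R2), each point of $\Sigma$ equals $(v(0),|\nabla v(0)|)$ for a solution $v$ which is a limit of translates of $u$. The pair $(v,|\nabla v|)$ takes its values in $\Sigma$. The set of contact levels is closed. So it suffices to show that each contact level $z_0>0$ is a limit of smaller ones.

\medskip
{\it The case $z_0=1$.} Take $v$ with $v(0)=1$. Since $U^{-1}(v)$ is $1$-Lipschitz, $v(x)\ge U(|x|)$ near $0$. We claim that equality holds somewhere on each small sphere $|x|=r$. At such a point the gradients agree, so $U(r)$ is a contact level.

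Suppose instead that $v>U(r)$ on that sphere, and let
$$w_y(x)=(1-\eps)U(|x-y|)+\eps.$$
For $\eps$ small and then $|y|$ small, $v-w_y$ attains its minimum over $\bar B_r$ at an interior point $x_1$. By Definition \ref{def}, $v$ is not constant near $0$. So we can take $y$ arbitrarily small with $\nabla v(y)\ne0$, and then $x_1\ne y$. Thus $w_y$ is an admissible test function at $x_1$, and
$$U(|x_1|)^q\le v(x_1)^q\le(1-\eps)^{1+\alpha}U(|x_1-y|)^q.$$
This is impossible when $|y|$ is small enough.

\medskip
{\it The case $0<z_0<1$.} Suppose that $[z_0-\delta,z_0)$ contains no contact level. We may assume that $J=[z_0-\delta,z_0+\delta]\subset(0,1)$, and that $z_0-\delta>z_*$ if $z_0>z_*$. Let $\chi(z)=e^{K(z_0-z)}-1$, with $K$ large to be chosen, and let
$$m=\max\{t-g(z)+\eps\chi(z):\ (z,t)\in\Sigma,\ z\in J\}\ge0.$$
Let $(z,t)$ be a maximum point, realized by a solution $v$ at the origin. Since $t\le g(z)$, we have $0\le m\le\eps\chi(z)$, and so $z\le z_0$. For small $\eps$ we also have $z>z_0-\delta$ and $t>0$. With $\gamma=g-\eps\chi+m$, it follows that $|\nabla v|\le\gamma(v)$ near $0$, with equality at $0$.

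If $z=z_0$, then $m=0$, and both $g(v)$ and $\gamma(v)$ touch the $C^1$ function $|\nabla v|$ from above at $0$. This forces $\gamma'(z_0)=g'(z_0)$, which is false. So $z<z_0$, and $g$ is smooth near $z$. With $\eta=\eps e^{K(z_0-z)}$ we have, at $z$,
$$|\gamma-g|\le\eta,\qquad\gamma'=g'+K\eta,\qquad\gamma''=g''-K^2\eta.$$
The numbers $\gamma'(z)$ and $g'(z)$ are nonzero and have the same sign. Indeed, both are positive if $z_0\le z_*$, and both are negative for small $\eps$ if $z_0>z_*$.

Write $\cE_c[\gamma]=c\gamma^2(\gamma''-\Psi_c(z,\gamma,\gamma'))$. In a fixed neighborhood of the graph of $(g,g')$ over $J$, $\Psi_c$ is Lipschitz in its last two arguments, with some constant $C_0$. By (\ref{Eg}), for small $\eps$,
$$\gamma''-\Psi_c(z,\gamma,\gamma')\le\big(-K^2+C_0(1+K)\big)\eta.$$
This is negative if $K$ was chosen large, contradicting Lemma \ref{boch} with $\psi=0$.

\medskip
(ii) By scaling we may assume $\max_{\bar B}P=1$. Suppose that $P<1$ on $\partial B$, and let $\Sigma$ be the image of $\bar B$ under $(u,|\nabla u|)$. The points of $\Sigma$ that are close to the graph of $g$ come only from interior points of $B$. The proof of (i) uses only such points, so it applies, with translates of $u$ itself in place of $v$. It shows that $0$ is a contact level, whereas $\min_{\bar B}u>0$. \hfill$\Box$

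\bigskip
In the region where the model is convex, a single contact point determines the solution.

\begin{prop}\label{rig}
Let $q$ be critical, and let $(f,V,r_1)$ be either $(z^q,U,r_*)$ or $(0,r^{-\tau},0)$. Let $\rho\ge0$ be $1$-Lipschitz in $\R^N$, and suppose that $u=V(\rho)$ solves $F(\nabla u,D^2u)+f(u)=0$ in $\{\rho>r_1\}$. If $|\nabla\rho|=1$ at a point $x_0$ of this set, then there is $\bar x$ such that
$$\rho(x)=|x-\bar x|\qquad\mbox{for }|x-\bar x|\ge r_1.$$
\end{prop}

\noindent{\it Proof.} Let $g$ be associated with $V$, so that $g'>0$ at the heights considered. The function $w=g(u)-|\nabla u|$ is nonnegative and vanishes at $x_0$.

Suppose that $\varphi$ touches $w$ from below at a point $x$ near $x_0$. Apply Lemma \ref{boch} at $x$, with $\gamma=g-w(x)$ and $\psi=w(x)-\varphi$. By (\ref{Eg}), $\cE_{c_+}[\gamma]\le Cw(x)$, so
$$\M^-(D^2\varphi)\le C(|\nabla\varphi|+w)\quad\mbox{at }x.$$
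By (R4), $w\equiv0$ near $x_0$, that is, $|\nabla\rho|\equiv1$ there.

Now (\ref{umb}) applies at all these points, with $\gamma=g$ and $S=\sigma g/\rho$. It gives $D^2\rho=(I-\nabla\rho\otimes\nabla\rho)/\rho$, that is, $D^2(\rho^2/2)=I$. Since $|\nabla\rho|=1$, there is $\bar x$ such that $\rho=|x-\bar x|$ near $x_0$.

Let $O$ be the set of points of $G=\{|x-\bar x|>r_1\}$ near which $\rho=|x-\bar x|$. At a point of $G\cap\bar O$ we have $\rho>r_1$ and $|\nabla\rho|=1$. By the above, $\rho$ is the distance to a point nearby, and that point must be $\bar x$. So $O$ is open and closed in the connected set $G$. \hfill$\Box$

\section{Local estimates}

We use the following form of the selection argument of \cite{PQS}.

\begin{lemme}\label{sel}
Let $M$ be positive and continuous on $\bar B(x_0,d)$, with $T=dM(x_0)>1$. There is a ball $B(x_1,R)\subset B(x_0,d)$ such that $RM(x_1)\ge\sqrt T$ and $M\le(1-T^{-1/2})^{-1}M(x_1)$ in $B(x_1,R)$.
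\end{lemme}
{\it Proof.} Let $x_1$ maximize $(d-|x-x_0|)M(x)$, and take $R=(d-|x_1-x_0|)/\sqrt T$. \hfill$\Box$

\bigskip
\noindent{\it Proof of Theorem \ref{est}(i).} By (\ref{Pchar}), $u\le P^\beta$ and $|\nabla u|\le P^{\beta+1}\max g$. So it is enough to prove that $P\le C/d$.

Suppose this fails. Apply Lemma \ref{sel} with $M=P$, then translate and rescale. We obtain positive solutions $u_j$ in balls $B_{R_j}$ such that
$$R_j\to\infty,\qquad P_j\le1\ \mbox{ in }B_{R_j},\qquad P_j(0)\to1.$$
A subsequence converges in $C^1_{\rm loc}$ to a solution $u$ in $\R^N$. It satisfies $0\le u\le1$ and $|\nabla u|\le g(u)$, with equality in the last inequality at the origin.

By Proposition \ref{mp}(i), $0$ is a contact level. So a limit $v\ge0$ of translates of $u$ has $v(0)=0$ and $|\nabla v(0)|=g(0)=|U'(R_0)|>0$. This is impossible for a nonnegative $C^1$ function. \hfill$\Box$

\bigskip
When $q$ is critical, $g(0)=0$ and the last step fails. We show instead that, around a point where $P$ is almost maximal, $u$ decays as fast as $U$.

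\begin{lemme}\label{decay}
Let $q$ be critical. There is $\eps_0\in(0,1)$ with the following property. Let $u$ be a positive solution of (\ref{E}) in $B(x_0,R)$ with $P\le1$. If $P(x_0)\ge1-\eps_0$ and $\rho(x_0)\ge1/\eps_0$, then
\begin{equation}\label{dec}
\rho(x)>\tfrac12|x-x_0|-2\rho(x_0)\qquad\mbox{for }|x-x_0|\le\eps_0R.
\end{equation}
\end{lemme}

\noindent{\it Proof.} Otherwise there are counterexamples $u_j$ in $B_{R_j}$, with $x_0=0$ and $\eps_0=1/j$. Let $t_j\le R_j/j$ be the smallest radius at which (\ref{dec}) fails. Then $t_j\ge4\rho_j(0)\to\infty$.

The functions $\tilde\rho_j(x)=\rho_j(t_jx)/t_j$ are $1$-Lipschitz in $B_j$. Along a subsequence they converge locally uniformly to a $1$-Lipschitz function $\rho_\infty\ge0$ on $\R^N$. With $\ell=\rho_\infty(0)$,
\begin{equation}\label{lim}
\rho_\infty\ge\tfrac12|x|-2\ell\ \mbox{ in }\bar B_1,\ \mbox{ with equality at some }x^*\in\partial B_1.
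\end{equation}
By Proposition \ref{rad}(iii), the functions $v_j(x)=L^{-1}t_j^\tau u_j(t_jx)$ converge to $\rho_\infty^{-\tau}$ locally uniformly in $\{\rho_\infty>0\}$. They solve
$$F(\nabla v_j,D^2v_j)+L^{q-1-\alpha}\,t_j^{(q-1-\alpha)(\beta-\tau)}\,v_j^q=0,$$
and $\beta<\tau$. By (R2), $\rho_\infty^{-\tau}$ solves $F=0$ in $\{\rho_\infty>0\}$, and $\nabla\tilde\rho_j\to\nabla\rho_\infty$ locally uniformly there.

If $\ell>0$, put $y_j=0$. If $\ell=0$, use Proposition \ref{mp}(ii) to choose $y_j$ with $|y_j|=1/2$ and $P_j(t_jy_j)\ge P_j(0)$. In both cases we may assume that $y_j\to y$, and $\rho_\infty(y)>0$ by (\ref{lim}).

Put $s_j=1/P_j(t_jy_j)$ and $z_j=u_j(t_jy_j)$. Then $s_j\to1$ and $z_j\to0$. Since $g(z)$ is asymptotic to a multiple of $z^{1+1/\tau}$ as $z\to0$,
$$|\nabla\tilde\rho_j(y_j)|=g_{s_j}(z_j)/g(z_j)\to1.$$
So $|\nabla\rho_\infty(y)|=1$, and Proposition \ref{rig} gives $\rho_\infty=|x-\bar x|$, with $|\bar x|=\ell$. Then $\rho_\infty(x^*)\ge1-\ell>\frac12-2\ell$, which contradicts (\ref{lim}). \hfill$\Box$

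\bigskip
\noindent{\it Proof of Theorem \ref{est}(ii).} We may assume that $m=\inf_\Omega u>0$. Since $u\le P^\beta$, it is enough to prove that
\begin{equation}\label{harn}
M:=\big(m\,P^{\tau-\beta}\big)^{1/\tau}\le C/d.
\end{equation}
The quantity $M$ scales like the inverse of a length. If (\ref{harn}) fails, Lemma \ref{sel} and a rescaling give solutions $u_j\ge m_j>0$ in $B_{R_j}$ such that
$$P_j\le1\ \mbox{ in }B_{R_j},\qquad P_j(0)\to1,\qquad R_jm_j^{1/\tau}\to\infty.$$
As $m_j\le1$, we have $R_j\to\infty$. Since $U(r)\le Cr^{-\tau}$,
\begin{equation}\label{small}
\sup_{B_{R_j}}\rho_j\le Cm_j^{-1/\tau}=o(R_j).
\end{equation}

We claim that, along a subsequence, there is a fixed point $x_0$ with $P_j(x_0)\ge1-\eps_0$ and $\rho_j(x_0)\ge1/\eps_0$. If $\rho_j(0)$ is unbounded, take $x_0=0$. Otherwise a subsequence converges in $C^1_{\rm loc}$ to a positive solution in $\R^N$ with $P\le1=P(0)$. By Proposition \ref{mp}(i), every small height is a contact level of this solution. So it has a point $x_0$ with $P(x_0)>1-\eps_0$ and $\rho(x_0)>1/\eps_0$, and the claim follows.

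Lemma \ref{decay} in $B(x_0,R_j/2)$ now gives $3\sup\rho_j\ge\eps_0R_j/4$, which contradicts (\ref{small}). \hfill$\Box$

\section{Liouville and existence results}

\subsection{The subcritical case}

{\it Proof of Theorem \ref{liou}.} If $q$ is not subcritical, $U(|x|)$ is a positive solution in $\R^N$. Indeed it is classical away from the origin, and at the origin its gradient vanishes, so there is nothing to test. If $q$ is subcritical, apply Theorem \ref{est}(i) in $B_R$ and let $R\to\infty$. \hfill$\Box$

\bigskip
\noindent{\it Proof of Corollary \ref{dir}.} A positive supersolution of $\M(D^2u)+\bar\lambda u=0$ in $\Omega$, continuous on $\bar\Omega$, is a multiple of the eigenfunction \cite[Theorem 3.3]{A}. This excludes $\lambda\ge\bar\lambda$.

Let $\lambda<\bar\lambda$. We follow the degree argument of \cite{QS}. For $t\ge0$ and $v\ge0$ in $C(\bar\Omega)$, let $w=T_tv$ be the solution of
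$$\M(D^2w)-|\lambda|w=-(\lambda+|\lambda|)v-v^q-t\ \mbox{ in }\Omega,\qquad w=0\ \mbox{ on }\partial\Omega.$$
The maps $T_t$ form a compact homotopy of the cone of nonnegative functions.

If $v=\theta T_0v$ with $\theta\in[0,1]$, then $\M(D^2v)+(\lambda+\|v\|_\infty^{q-1})v\ge0$. When $\|v\|_\infty^{q-1}<\bar\lambda-\lambda$, the maximum principle of \cite{BD} gives $v=0$. So $T_0$ has index $1$ on small balls of the cone.

Choose $t_0>0$ such that $\lambda z+z^q+t_0\ge(\bar\lambda+1)z$ for all $z\ge0$. By the definition of $\bar\lambda$, $T_{t_0}$ has no fixed point.

Suppose that the fixed points of $T_t$, $0\le t\le t_0$, are not uniformly bounded. Rescaling at their maximum points gives a bounded positive solution of $\M(D^2u)+u^q=0$, either in $\R^N$, or in $\{x_N>0\}$ with zero boundary values. The first case is excluded by Theorem \ref{liou}. In the second case, Quaas and Sirakov \cite[Section 3]{QS} proved by moving planes that every such solution is increasing in $x_N$; the proof is the same for both Pucci operators. But $u\le Cx_N^{-\beta}$ by Theorem \ref{est}(i), a contradiction.

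So $T_0$ has index $0$ on large balls, and it has a nonzero fixed point. This fixed point is positive by the strong maximum principle. \hfill$\Box$

\subsection{The critical case}

{\it Proof of Theorem \ref{class}.} Let $u$ be a positive solution in $\R^N$.

\medskip
\noindent{\bf Claim 1.} {\em $P$ is bounded.}

Let $m_1=\min_{\bar B_1}u$. Then $u\ge m_1|x|^{-\tau}$ for $|x|\ge1$. Otherwise the difference has a negative minimum in $\{|x|>1\}$, and testing there gives $0\le-u^q$. Thus $\inf_{B_R}u\ge m_1R^{-\tau}$ for $R\ge1$. Applying (\ref{harn}) in $B_R$ and letting $R\to\infty$, we get $P^{\tau-\beta}\le C/m_1$.

After a rescaling we assume from now on that $\sup P=1$.

\medskip
\noindent{\bf Claim 2.} {\em $u(x)\to0$ as $|x|\to\infty$.}

Take $x_j$ with $P(x_j)\to1$. Either $u(x_j)\to0$, or $u$ has a positive contact level. In the second case all smaller heights are contact levels, by Proposition \ref{mp}(i). In both cases there is $x_0$ with $P(x_0)\ge1-\eps_0$ and $\rho(x_0)\ge1/\eps_0$. Lemma \ref{decay}, with $R$ arbitrary, shows that $\rho\to\infty$ at infinity.

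\medskip
\noindent{\bf Claim 3.} {\em $P=1$ at some point.}

Suppose that $P<1$ everywhere. For an increasing positive function $\gamma(z)$, put $\omega=z\gamma'/\gamma$ and $\Lambda=z^{q+1}\gamma^{-2-\alpha}$. With $c=c_+$, a direct computation gives
\begin{align*}
z^2\gamma^{-3}\cE_c[\gamma]&=c\,z\omega'+H(\omega,\Lambda),\\
H(\omega,\Lambda)&=c(\omega^2-\omega)+\big(q-(1+\alpha)\omega\big)\Lambda-(\Lambda+c\omega)^2/\sigma.
\end{align*}
Let $k=1+1/\tau$. Since $ck/\sigma=1/\tau$, we have $\partial_\omega H(k,0)=c$.

Denote by $\omega_s$ and $\Lambda_s$ the functions corresponding to $\gamma=g_s$. They are obtained from $\omega_1$ and $\Lambda_1$ by the substitution $z\mapsto s^\beta z$. By Proposition \ref{rad}(iii) and $\tau>\beta$, we have $\Lambda_1\to0$ as $z\to0$. For small $z=U(r)$, equation (\ref{ode}) gives $\Lambda_1+c\omega_1=\sigma U/(r|U'|)$, which tends to $\sigma/\tau$. So $\omega_1\to k$.

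Given a small $\delta>0$, fix $z_0<2^{-\beta}z_*$ such that $|\omega_s-k|+\Lambda_s\le\delta$ for $z\le z_0$ and $1\le s\le2$. The set $\{u\ge z_0\}$ is compact, by Claim 2. Moreover $s\,\partial_s\log g_s=\beta\omega_s-\beta-1$ is bounded for $z\le z_0$. So we can fix $s\in(1,2)$, close to $1$, such that
$$P<1/s\ \mbox{ on }\{u\ge z_0\},\qquad\log(g/g_s)\le\delta\ \mbox{ on }(0,z_0].$$
Let
$$\eps=\sup_{\{u\le z_0\}}u^{1/2}\log\frac{|\nabla u|}{g_s(u)}.$$
Since $\sup P>1/s$, we have $\eps>0$. The function under the supremum is at most $\delta u^{1/2}$, and it is negative where $u=z_0$. By Claim 2, the supremum is attained at a point where $u=z<z_0$.

Put $\eta(z)=\eps z^{-1/2}$ and $\gamma=g_se^\eta$. Then $\gamma(u)$ touches $|\nabla u|$ from above at that point, and $0<\eta\le\delta$ there. For this $\gamma$,
$$\omega=\omega_s-\eta/2,\qquad z\omega'=z\omega_s'+\eta/4,\qquad\Lambda=\Lambda_se^{-(2+\alpha)\eta}.$$
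In particular $\gamma'(z)>0$. Subtracting the identity $\cE_c[g_s]=0$, we find
$$z^2\gamma^{-3}\cE_c[\gamma]=\frac c4\,\eta-\frac c2\,\eta+O(\delta\eta).$$
This is negative if $\delta$ was chosen small, contradicting Lemma \ref{boch}.

\medskip
We can now conclude. By Claim 3 and Proposition \ref{mp}(i), there is a contact level in $(0,z_*)$. By Claim 2 it is attained at a point, and there $\rho>r_*$ and $|\nabla\rho|=1$. Proposition \ref{rig} gives $\rho(x)=|x-\bar x|$ for $|x-\bar x|\ge r_*$. Since $\rho$ is $1$-Lipschitz, $\rho(x)\ge|x-\bar x|$ everywhere.

Therefore $w=U(|x-\bar x|)-u$ is nonnegative, and it vanishes outside a ball. At a zero of $w$ other than $\bar x$, the two solutions have the same nonzero gradient, so both are $C^2$ nearby. Subtracting their equations gives $\M^-(D^2w)\le C(|\nabla w|+w)$ near that point. By (R4), the zero set of $w$ is open and closed in $\R^N\setminus\{\bar x\}$. Hence $w\equiv0$. \hfill$\Box$

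\section{Appendix: Properties of the radial solution}

We first construct $U$, for any $q>1+\alpha$. Let $\kappa=(1+\alpha)\sigma/c_-$. On a short interval, the contraction principle gives a solution of
$$U(r)=1-\int_0^r\Big(\frac{1+\alpha}{c_-}\,t^{-\kappa}\int_0^t\zeta^\kappa U(\zeta)^q\,d\zeta\Big)^{1/(1+\alpha)}dt.$$
It satisfies $|U'|^\alpha(c_-U''+\sigma U'/r)+U^q=0$. The function
$$E=\sigma|U'|^{1+\alpha}/r-U^q$$
has the sign of $U''$, and it tends to $\frac\kappa{\kappa+1}-1<0$ as $r\to0$. So $U''<0$ near $0$, and $U$ solves (\ref{ode}) there.

We continue $U$ as a solution of (\ref{ode}) while $U>0$ and $U'<0$. Then $E$ still has the sign of $U''$. The equation gives $U''\le(\tau+1)|U'|/r$, that is,
\begin{equation}\label{mono}
r^{\tau+1}|U'|\ \mbox{ is nondecreasing}.
\end{equation}
Also $|U'|$ can increase only where $E<0$, and there $\sigma|U'|^{1+\alpha}<r$. So $U'$ neither vanishes nor blows up, and $U$ exists as long as it is positive.

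\bigskip
\noindent{\it Proof of Proposition \ref{rad}.} (iii) In the subcritical case this follows from (\ref{mono}). In the critical case, $r^{\tau+1}|U'|$ has a positive limit by (\ref{mono}). The limit is finite because $U(r)=\int_r^\infty|U'|=O(r^{-\tau})$, and the assertion follows.

\medskip
(i) Let $V=U^{-1/\beta}$, so that $W=\beta V'$. We have $V'(0)=0$, and $V'\to\infty$ as $r\to R_0$, by (iii). It remains to show that $V''>0$. In the variables $x=V/r$, $y=V'$ and the time $t=\log r$, equation (\ref{ode}) becomes the locally Lipschitz autonomous system
$$\dot x=y-x,\qquad x\dot y=G(x,y):=(\beta+1)y^2-\phi_*^{-1}\big(\sigma xy-\beta^{-1-\alpha}y^{-\alpha}\big)$$
in the quadrant $x,y>0$. The function $G$ decreases in $x$, at a rate that is locally bounded away from zero. As $t\to-\infty$ we have $x\to\infty$ and $y\to0$, and $\dot y>0$ because $U''<0$.

Suppose that $\dot y$ vanishes for the first time at $t_1$, at the point $(x_1,y_1)$. The orbit up to $t_1$ is a graph $x=\Xi(y)$, $0<y\le y_1$. The point $(x_1,y_1)$ is not an equilibrium, so $\dot x(t_1)\ne0$. Since $y-y_1=o(t-t_1)$, for $t$ near $t_1$ the quantity $\dot y=G/x$ has the sign of $-\dot x(t_1)(t-t_1)$. Therefore $\dot x(t_1)>0$, and just after $t_1$ the orbit enters the region
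$$\{0<y<y_1,\ x>\Xi(y)\}.$$
It cannot leave through the graph of $\Xi$, since it is not periodic. It cannot leave through the ray $\{y=y_1,\ x>x_1\}$, where $G<0$. So $y$ stays bounded, a contradiction.

\medskip
(ii) Let $Z=r|U'|/U=\beta rV'/V$. By (i), $rV'-V$ is increasing. While it is nonpositive, $V/r$ is nonincreasing, so $Z$ increases from $0$. Once it is positive, $Z>\beta>1/q$. Hence $qZ-1$ changes sign at most once, from negative to positive.

Differentiating $E$ and using $E=|U'|^\alpha\phi_*(U'')$, we get
$$rE'=-\Big(1+\frac{(1+\alpha)\sigma}{c}\Big)E+U^q(qZ-1),$$
with $c=c_\pm$ according to the sign of $E$. After multiplication by a positive integrating factor, $E$ is therefore first strictly decreasing and then strictly increasing. It is negative near $0$, and positive near $R_0$ by (iii). So it has exactly one zero $r_*$, where it changes sign. \hfill$\Box$

\end{document}
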